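\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Sph}{\mathbf S}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Pos}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title[Total curvature in symmetric spaces]{The total curvature inequality in symmetric spaces and products of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
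We prove that the total Gauss--Kronecker curvature of a convex hypersurface is at least the volume of the Euclidean unit sphere in every simply connected symmetric space of nonpositive curvature, and in the product of such a space with any number of Cartan--Hadamard surfaces. The Chern--Lashof inequality holds in these spaces in every codimension. In an arbitrary Cartan--Hadamard manifold, the lower bound holds whenever the curvature tensor is that of a symmetric space along the hypersurface. We also remove the regularity and dimension restrictions from a monotonicity theorem of Ghomi and Stavroulakis. The main step is an inequality for the exterior angles of a finite set, proved by a trace identity and a central limit theorem for tensor powers of positive matrices.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Cartan--Hadamard manifold} $M^n$ is a complete simply connected Riemannian manifold with sectional curvature $K\le0$. A \emph{convex hypersurface} $\Gamma$ is the boundary of a compact convex set $\Omega\subset M$ with interior points. If $\Gamma$ is $C^{1,1}$, its \emph{total curvature} $\G(\Gamma)$ is the integral of the determinant of its shape operator. In general $\G(\Gamma):=\lim_{t\searrow0}\G(\Gamma_t)$, where the outer parallel hypersurfaces $\Gamma_t$ are $C^{1,1}$; see \cite[Sec.~2.4]{GSt}. A long-standing problem \cite{WS}, \cite[p.~66]{BGS} asks whether
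\begin{equation}\label{eq:main}
\G(\Gamma)\ge|\Sph^{n-1}|.
\end{equation}
Small geodesic spheres show that the constant cannot be improved in any $M$.

\subsection*{Previous results}
For $n\le3$, \eqref{eq:main} follows from the Gauss--Bonnet theorem. For $n\ge4$ it has been proved in the following cases.
\begin{itemize}
\item $\Gamma$ is a geodesic sphere (Ghomi--Spruck \cite{GSp}).
\item $M=\Hy^n$ (Borb\'ely \cite{Bo}). More generally, $K$ is constant near $\Gamma$, or $K$ is constant on $\Gamma$ and $\Gamma$ is $C^{1,1}$ (Ghomi--Stavroulakis \cite{GSt}). In these cases $\G(\Gamma)\ge\G(\gamma)$ for every convex hypersurface $\gamma$ nested inside $\Gamma$.
\item $M$ has nullity index at least $n-3$ (Ghomi \cite{G1}).
\item $-b^2\le K\le-a^2<0$, $\Gamma$ is smooth, and either $\operatorname{diam}\Gamma\le\delta_na/b^2$, or $n=4,5$ and $a^2/b^2\ge\lambda_n$, where $\lambda_4\approx0.58$ and $\lambda_5\approx0.83$ (Ghomi \cite{G2}).
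\end{itemize}
In general symmetric spaces, Li, Lin and Xu \cite{LLX} obtained a lower bound which depends on the diameter of $\Gamma$ and on a lower bound for $K$. Inequality \eqref{eq:main} implies the Euclidean isoperimetric inequality in $M$ \cite{GSp}. Proofs of the latter have recently appeared for $n\le9$ \cite{CGW} and for all $n$ \cite{OA}, but it is not known to imply \eqref{eq:main}.

\subsection*{New results}
Write $\log_p=\exp_p^{-1}$. For points $p_1,\dots,p_N\in M$, the \emph{exterior angle} $\alpha_i$ at $p_i$ is the proportion of unit vectors $\nu\in T_{p_i}M$ such that $\langle\nu,\log_{p_i}p_j\rangle\le0$ for all $j$.

\begin{mainthm}\label{thm:A}
Let $M^n=S\times\Sigma_1\times\dots\times\Sigma_k$, with $n\ge2$ and $k\ge0$, be a Riemannian product, where $S$ is a simply connected symmetric space with $K\le0$ (possibly a point) and the $\Sigma_i$ are arbitrary Cartan--Hadamard surfaces.
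\begin{enumerate}
\item[(a)] The exterior angles of every nonempty finite subset of $M$ satisfy $\sum_i\alpha_i\ge1$.
\item[(b)] Every convex hypersurface $\Gamma\subset M$ satisfies $\G(\Gamma)\ge|\Sph^{n-1}|$.
\item[(c)] Every closed $C^2$ immersed submanifold of $M$ of positive dimension and codimension, with unit normal bundle $\Lambda$ and shape operators $A_\nu$, satisfies
\[
\int_\Lambda|\det A_\nu|\ge2|\Sph^{n-1}|.
\]
\end{enumerate}
\end{mainthm}

There is no restriction on dimension, rank, pinching or diameter. To our knowledge, (b) is new already for $\Hy^2\times\Hy^2$ and $SL_3(\R)/SO_3$. Part (c) extends the inequality of Chern and Lashof \cite{CL} from $\R^n$ to these spaces.

The next two theorems concern arbitrary Cartan--Hadamard manifolds. They improve the two conclusions of \cite{GSt}. Say that the curvature tensor $R$ is \emph{symmetric along $\Gamma$} if it is preserved by parallel transport along Lipschitz curves in $\Gamma$, and at one point of $\Gamma$ it agrees, under a linear isometry, with the curvature tensor of a symmetric space. This holds if $K$ is constant on $\Gamma$, meaning that it has the same value on all planes in $T_xM$ for all $x\in\Gamma$. It also holds if $\nabla R=0$ near $\Gamma$.

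\begin{mainthm}\label{thm:B}
Let $\Gamma$ be a convex hypersurface in a Cartan--Hadamard manifold $M^n$, $n\geq2$. If $R$ is symmetric along $\Gamma$, then $\G(\Gamma)\ge|\Sph^{n-1}|$.
\end{mainthm}

\begin{mainthm}\label{thm:C}
Let $\Gamma,\gamma$ be convex hypersurfaces in a Cartan--Hadamard manifold $M^n$, with $\gamma$ in the interior of the body bounded by $\Gamma$. If $K$ is constant on $\Gamma$, then $\G(\Gamma)\ge\G(\gamma)$.
\end{mainthm}

Theorem~\ref{thm:C} is proved in \cite{GSt} when $n=3$, when $\Gamma$ is $C^{1,1}$, or when $K$ is constant on a neighborhood of $\Gamma$. Monotonicity fails in general \cite{De}, and even in symmetric spaces (Remark~\ref{rem:nonmonotone}), so Theorems~\ref{thm:A} and~\ref{thm:B} need a different method. We do not prove \eqref{eq:main} in all Cartan--Hadamard manifolds, and we do not study the case of equality. The results of \cite{G1,G2} cover some manifolds that ours do not.

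\subsection*{Method}
In $\R^n$ the normal cones of a finite set tile space, so $\sum\alpha_i=1$. In a curved space these cones lie in different tangent spaces. For points $H_i$ in the space of positive definite matrices, we replace the tiling by the identity
\[
\sum_i\tau\Big(\big(\textstyle\sum_jH_j^{\otimes m}\big)^{-1}H_i^{\otimes m}\Big)=1,
\]
where $\tau$ is the normalized trace. We show that the upper limit of the $i$th term as $m\to\infty$ is at most $\alpha_i$ (Section~\ref{sec:matrices}). The inequality $\sum\alpha_i\ge1$ then passes to every Cartan--Hadamard manifold whose finite subsets embed almost isometrically in rescaled matrix spaces (Section~\ref{sec:matricial}). All Cartan--Hadamard surfaces have this property (Section~\ref{sec:surfaces}). Section~\ref{sec:limit} passes from finite sets to curvature integrals. Sections~\ref{sec:rolling} and~\ref{sec:monotone} prove Theorems~\ref{thm:B} and~\ref{thm:C}.

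We write $d$ for distance, and use the following standard facts about Cartan--Hadamard manifolds \cite{BGS,BH}. The map $\log_p$ is $1$-Lipschitz, the distance from a convex set is a convex function, and the midpoint $m$ of $x,x'$ satisfies
\begin{equation}\label{eq:CN}
d(y,x)^2+d(y,x')^2\ge2d(y,m)^2+\tfrac12d(x,x')^2\qquad\text{for all }y.
\end{equation}

\section{Exterior angles in the space of positive matrices}\label{sec:matrices}

For a real positive semidefinite matrix $G$, let $\mathcal O(G)$ be the probability that all coordinates of a centered Gaussian vector with covariance $G$ are nonpositive. Then $\mathcal O(cG)=\mathcal O(G)$ for $c>0$. The function $\mathcal O$ is upper semicontinuous, since Gaussian laws depend weakly continuously on $G$ and the orthant is closed. The direction of a standard Gaussian vector is uniformly distributed, so
\begin{equation}\label{eq:gram}
\alpha_i=\mathcal O(G^i),\qquad G^i_{jk}:=\langle\log_{p_i}p_j,\log_{p_i}p_k\rangle.
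\end{equation}

For square matrices of any size, let $\tau$ be the trace divided by the size, $\|A\|$ the operator norm, and $\|A\|_2=\tau(A^*A)^{1/2}$. Let $\Pos_q$ be the space of positive definite Hermitian $q\times q$ matrices with the metric $\langle U,V\rangle_H=\tau(H^{-1}UH^{-1}V)$. This is a Cartan--Hadamard manifold, the maps $H\mapsto g^*Hg$ with $g\in GL_q(\C)$ are isometries, and the exponential map at the identity is the matrix exponential \cite[Ch.~6]{Bh}. Setting $L(H,H')=\log(H^{-1/2}H'H^{-1/2})$, we therefore have
\begin{equation}\label{eq:L}
d(H,H')=\|L(H,H')\|_2,\qquad
\langle\log_HH',\log_HH''\rangle=\tau\big(L(H,H')L(H,H'')\big).
\end{equation}
The substitution $H\mapsto H\oplus H^{-1}$ replaces $L$ by $L\oplus(-L)$. It preserves the quantities \eqref{eq:L}, so we may always assume that $\tau(L)=0$.

Let $L_1,\dots,L_N$ be traceless Hermitian matrices, and let $(X_1,\dots,X_N)$ be a centered Gaussian vector with covariance $\tau(L_jL_k)$. For $m\ge1$ put
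\[
Q_j=\frac1{\sqrt m}\sum_{r=1}^m1^{\otimes(r-1)}\otimes L_j\otimes1^{\otimes(m-r)}.
\]
Then $\|Q_j\|_2=\|L_j\|_2$ and $e^{\sqrt mQ_j}=(e^{L_j})^{\otimes m}$. The next lemma is the tracial case of the noncommutative central limit theorem \cite{GW}. We include the proof.

\begin{lemma}\label{lem:clt}
For any indices $j_1,\dots,j_s$ and bounded continuous functions $f_1,\dots,f_s$,
\[
\lim_{m\to\infty}\tau\big(f_1(Q_{j_1})\cdots f_s(Q_{j_s})\big)=\mathbf E\big[f_1(X_{j_1})\cdots f_s(X_{j_s})\big].
\]
\end{lemma}

\begin{proof}
Suppose first that $f_l(x)=e^{it_lx}$. Since $\tau(L_j)=0$ and $\tau(L_jL_k)=\tau(L_kL_j)$, the trace equals
\[
\Big[\tau\Big(\prod_le^{it_lL_{j_l}/\sqrt m}\Big)\Big]^m
=\Big[1-\frac1{2m}\tau\Big(\big(\textstyle\sum_lt_lL_{j_l}\big)^2\Big)+O(m^{-3/2})\Big]^m,
\]
which has the required limit. By linearity the lemma holds for trigonometric polynomials.

Given a bounded continuous $f$ and $\eta\in(0,1)$, choose a trigonometric polynomial $p$ of large period with $|p|\le\sup|f|+1$ on $\R$ and $|f-p|\le\eta$ on $[-1/\eta,1/\eta]$. Then $|f(x)-p(x)|\le C\eta(1+|x|)$ on $\R$. Hence $\|(f-p)(Q_j)\|_2=O(\eta)$ uniformly in $m$, and $\mathbf E|(f-p)(X_j)|=O(\eta)$. Since $|\tau(ABC)|\le\|A\|\|B\|_2\|C\|$, replacing the $f_l$ by such polynomials, one at a time, changes both sides by $O(\eta)$.
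\end{proof}

\begin{lemma}\label{lem:softmax}
Suppose that one of the $L_j$ is zero, and let $B=\big(\sum_je^{\sqrt mQ_j}\big)^{-1}$. Then
\[
\limsup_{m\to\infty}\tau(B)\le\mathbf P(X_j\le0\text{ for all }j).
\]
\end{lemma}

\begin{proof}
Inversion reverses the order of positive definite matrices. So $B\le e^{-\sqrt mQ_j}$ for every $j$, and in particular $B\le1$. Fix $\eps>0$ and a continuous $f\colon\R\to[0,1]$ with $f=1$ on $(-\infty,\eps]$ and $f=0$ on $[2\eps,\infty)$. Put $F_j=f(Q_j)$ and $F=F_1\cdots F_N$. Then
\[
\|B^{1/2}(1-F_j)\|^2=\|(1-F_j)B(1-F_j)\|\le\|(1-F_j)^2e^{-\sqrt mQ_j}\|\le e^{-\eps\sqrt m}.
\]
Since $1-F=\sum_j(1-F_j)F_{j+1}\cdots F_N$, it follows that
\[
\tau(B)^{1/2}=\|B^{1/2}\|_2\le\|B^{1/2}F\|_2+Ne^{-\eps\sqrt m/2}\le\|F\|_2+Ne^{-\eps\sqrt m/2}.
\]
By Lemma~\ref{lem:clt}, $\|F\|_2^2=\tau(F_N\cdots F_1F_1\cdots F_N)$ converges to $\mathbf E\prod_jf(X_j)^2$, which is at most $\mathbf P(X_j\le2\eps\text{ for all }j)$. Now let $\eps\to0$.
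\end{proof}

\begin{proposition}\label{prop:matrix}
The exterior angles of any points $H_1,\dots,H_N\in\Pos_q$ satisfy $\sum_i\alpha_i\ge1$.
\end{proposition}

\begin{proof}
We may assume that all $L(H_i,H_j)$ are traceless. Let $T_i=H_i^{\otimes m}$ and $T=\sum_iT_i$. Then
\[
1=\sum_i\tau(T^{-1}T_i)=\sum_i\tau\Big(\big(\textstyle\sum_jT_i^{-1/2}T_jT_i^{-1/2}\big)^{-1}\Big).
\]
Fix $i$ and set $L_j=L(H_i,H_j)$. Then $L_i=0$ and $T_i^{-1/2}T_jT_i^{-1/2}=e^{\sqrt mQ_j}$. By Lemma~\ref{lem:softmax}, \eqref{eq:gram} and \eqref{eq:L}, the upper limit of the $i$th term is at most $\alpha_i$.
\end{proof}

The partition of unity $\sum_iT^{-1/2}T_iT^{-1/2}=1$ behind this proof is known in quantum information theory as the pretty good measurement \cite{HW}.

\section{Matricial manifolds}\label{sec:matricial}

\begin{definition}
A Cartan--Hadamard manifold $M$ is \emph{matricial} if, for every finite $F\subset M$ and $\eps>0$, there are $q\geq1$, $c>0$ and $\phi\colon F\to\Pos_q$ such that
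\[
|c\,d(\phi(x),\phi(y))-d(x,y)|<\eps\qquad\text{for all }x,y\in F.
\]
\end{definition}

\begin{lemma}\label{lem:products}
Products of matricial manifolds are matricial. Simply connected symmetric spaces with $K\le0$ are matricial.
\end{lemma}

\begin{proof}
Given a finite subset of $M_1\times M_2$, choose $(\phi_1,c_1)$ and $(\phi_2,c_2)$ for its two projections. We may assume that all the matrices $L$ are traceless and that $c_i^2=a_i/r$ for positive integers $a_1,a_2,r$. Put $\phi(x_1,x_2)=\phi_1(x_1)^{\otimes a_1}\otimes\phi_2(x_2)^{\otimes a_2}$. By \eqref{eq:L} and tracelessness,
\[
r^{-1}d(\phi(x),\phi(y))^2=c_1^2\,d(\phi_1(x_1),\phi_1(y_1))^2+c_2^2\,d(\phi_2(x_2),\phi_2(y_2))^2.
\]
This proves the first claim. A simply connected symmetric space with $K\le0$ is a product of lines and irreducible symmetric spaces of noncompact type. A line is isometric to $\Pos_1$. Each other factor is, after rescaling, a complete totally geodesic submanifold of some $SL_q(\R)/SO_q$ \cite[Sec.~2.6]{Eb}, which is totally geodesic in $\Pos_q$.
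\end{proof}

\begin{proposition}\label{prop:angles}
In a matricial manifold, the exterior angles of any points $p_1,\dots,p_N$ satisfy $\sum_i\alpha_i\ge1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:matrix} and the upper semicontinuity of $\mathcal O$, it suffices to approximate all the matrices $G^i$ in \eqref{eq:gram} by those of one configuration in a rescaled $\Pos_q$. Convergence of distances does not by itself give convergence of angles, so we first move the image points to suitable barycenters.

Let $v_{ij}=\log_{p_i}p_j$. Fix $s\in(0,1)$ and put $x_{ij}^\pm=\exp_{p_i}(\pm sv_{ij})$. Take a sequence of maps $x\mapsto\hat x$ from the finite set $\{p_i,x_{ij}^\pm\}$ into rescaled spaces $\Pos_q$, whose errors in distance tend to zero. Below, $o(1)$ refers to this sequence with $s$ fixed. All other constants depend only on $M$ and the $p_i$.

Let $b_i$ minimize $f_i(y)=\sum_{j,\pm}d(y,\hat x_{ij}^\pm)^2$. Let $m_{ij}$ be the midpoint of $\hat x_{ij}^+$ and $\hat x_{ij}^-$, and put $c_i=\frac12\sum_jd(\hat x_{ij}^+,\hat x_{ij}^-)^2$. By \eqref{eq:CN},
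\[
f_i(y)\ge c_i+2\sum_jd(y,m_{ij})^2,\qquad\text{while}\qquad f_i(b_i)\le f_i(\hat p_i)=c_i+o(1).
\]
So both $b_i$ and $\hat p_i$ are within $o(1)$ of $m_{i1}$, and $d(b_i,\hat p_i)=o(1)$.

Put $w_{ij}=\log_{b_i}b_j$ and $w_{ij}^\pm=\log_{b_i}\hat x_{ij}^\pm$. Then $|w_{ij}|=|v_{ij}|+o(1)$ and $|w_{ij}^\pm|=s|v_{ij}|+o(1)$. Since $\log_{b_i}$ is $1$-Lipschitz, for any signs $\sigma,\sigma'$ we have
\[
|w_{ij}^\sigma-w_{ik}^{\sigma'}|^2\le d(x_{ij}^\sigma,x_{ik}^{\sigma'})^2+o(1)\le s^2|\sigma v_{ij}-\sigma'v_{ik}|^2+Cs^4+o(1).
\]
Consequently
\begin{equation}\label{eq:onesided}
\langle w_{ij}^\sigma,w_{ik}^{\sigma'}\rangle-\sigma\sigma's^2\langle v_{ij},v_{ik}\rangle\ge-Cs^4-o(1).
\end{equation}
The equation $\nabla f_i(b_i)=0$ says that $\sum_{j,\sigma}w_{ij}^\sigma=0$. So the left sides of \eqref{eq:onesided} sum to zero over $j,k,\sigma,\sigma'$, and each of them is $O(s^4)+o(1)$.

Finally, $|w_{ij}-w_{ij}^+|\le(1-s)|v_{ij}|+o(1)$. Together with the norms above, this gives $\langle w_{ij},w_{ij}^+\rangle\ge s|v_{ij}|^2-o(1)$, and hence $|w_{ij}^+-sw_{ij}|=o(1)$. Therefore
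\[
\langle w_{ij},w_{ik}\rangle=\langle v_{ij},v_{ik}\rangle+O(s^2)+o(1).
\]
As $s$ is arbitrarily small, the configurations $(b_i)$ give the required approximation.
\end{proof}

\section{Surfaces are matricial}\label{sec:surfaces}

\begin{proposition}\label{prop:surfaces}
Every Cartan--Hadamard surface $\Sigma$ is matricial.
\end{proposition}

The maps into $\Pos_q$ come from the equation $y^{(q)}=\lambda^qPy$ for large $\lambda$. The asymptotic geometry of such maps has been studied in \cite{Ac,KNPS}. Here we also let $q$ be large, so that the flat metrics $|P|^{2/q}|dz|^2$ approximate the given one. We prove the estimates that we need.

\begin{proof}
Fix a finite set $F\subset\Sigma$ and $\eps\in(0,1)$. By uniformization, $\Sigma$ is $\C$ or the unit disk with a metric $e^{2u}|dz|^2$, and $K\le0$ means $\Delta u\ge0$. Let $\mathcal T$ be the union of the geodesic segments joining points of $F$, and let $D$ be a round disk with $\mathcal T\subset D\Subset\Sigma$.

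\smallskip\noindent\emph{Step 1: approximation of the metric.}
On $D$ we have
\[
u(z)=\re g(z)+\int_D\log|z-z'|\,d\mu(z'),
\]
where $g$ is holomorphic and $\mu$ has the bounded nonnegative density $\Delta u/2\pi$. Deleting the part of $\mu$ in a thin neighborhood of $\mathcal T$ changes the integral and its gradient uniformly little, since $\log|z|$ and $1/|z|$ are locally integrable. The remaining measure is a weak limit, as $q\to\infty$, of measures $q^{-1}\sum_l\delta_{z_l}$ with finitely many points $z_l$ in its support. This support is disjoint from $\mathcal T$. So, setting
\[
P=e^{qg}\prod_l(z-z_l),\qquad v=q^{-1}\log|P|,
\]
we can make $|v-u|+|\nabla v-\nabla u|$ as small as we like on $\mathcal T$, with $q\ge3$.

Along a path $z(t)$ which avoids the zeros of $P$, let $a(t)$ be a continuous $q$th root of $P(z(t))$ and put $w=a\dot z$. On a unit speed geodesic we have $\ddot z+2u_z\dot z^2=0$, so
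\[
|w|=e^{v-u},\qquad \dot w/w=2(v-u)_z\dot z.
\]
Replace each segment of $\mathcal T$ by a $C^2$-close real analytic path with the same endpoints, and reparametrize it so that $|w|=1$. With a suitable choice of $q$ and $P$, any two points of $F$ at distance $\ell>0$ are then joined by a real analytic path $z\colon[0,\ell']\to D\setminus P^{-1}(0)$ with
\begin{equation}\label{eq:path}
|w|=1,\qquad|\dot w|\le\eps,\qquad|\ell'-\ell|\le\eps.
\end{equation}
We now fix $q$, $P$ and these paths. Constants below may depend on them, but not on $\lambda$.

\smallskip\noindent\emph{Step 2: the map.}
For $\lambda>0$ let $y_1,\dots,y_q$ be a basis of holomorphic solutions of $y^{(q)}=\lambda^qPy$ on $D$. Where $P(z)\ne0$, choose $a$ with $a^q=P(z)$ and set
\[
Y_{kj}=(\lambda a)^{-k}y_j^{(k)}(z)\quad(0\le k<q,\ 1\le j\le q),\qquad\phi(z)=Y^*Y.
\]
The matrix $Y$ is invertible, and another choice of $a$ multiplies it on the left by a unitary matrix. So $\phi(z)\in\Pos_q$ depends only on $z$. Give $\Pos_q$ the distance $d_\lambda=d/(\sqrt2\lambda)$.

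Along one of our paths, the rows of $Y$ satisfy $\dot Y_k=\lambda wY_{k+1}-k(\dot a/a)Y_k$, with $Y_q=Y_0$. Multiplying $Y$ on the left by a constant unitary matrix which diagonalizes the cyclic shift, we obtain
\begin{equation}\label{eq:ode}
\dot Y=(\lambda wZ+B)Y,\qquad Z=\operatorname{diag}(\zeta,\zeta^2,\dots,\zeta^q),\quad\zeta=e^{2\pi i/q},
\end{equation}
where $B(t)$ is continuous and independent of $\lambda$. Put $\xi(t)=\int_0^tw$ and $H(t)=\phi(z(t))$.

\smallskip\noindent\emph{Step 3: short distances.}
We claim that there is $h_0>0$, independent of $\lambda$, such that for $0\le t-s\le h_0$,
\begin{equation}\label{eq:short}
|\xi(t)-\xi(s)|-O(1/\lambda)\le d_\lambda(H(s),H(t))\le t-s+O(1/\lambda).
\end{equation}
Since $\tau(Z^2)=0$, the speed of $H$ in $\Pos_q$ is $\|\lambda(wZ+\bar wZ^*)+B+B^*\|_2=\sqrt2\lambda+O(1)$. This gives the upper bound, for all $s\le t$.

For the lower bound we use Levinson's method \cite{Le}. By analyticity, finitely many points divide $[0,\ell']$ into intervals on which none of the functions $\re((\zeta^j-\zeta^k)w)$ changes sign. Let $J$ be a closed subinterval of one of them, and put $E(t)=e^{\lambda\xi(t)Z}$. Then $UE$ solves \eqref{eq:ode} on $J$ provided that
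\[
U_{jk}(t)=\delta_{jk}+\int_{t_{jk}}^te^{\lambda(\zeta^j-\zeta^k)(\xi(t)-\xi(r))}(BU)_{jk}(r)\,dr.
\]
Take $t_{jk}$ to be the left endpoint of $J$ if $\re((\zeta^j-\zeta^k)w)\le0$ on $J$, and the right endpoint otherwise. The exponentials then have modulus at most $1$. For short $J$, the contraction principle gives a solution with $\|U-1\|\le C|J|$, uniformly in $\lambda$.

If $h_0$ is small, $[s,t]$ is the union of two such intervals $[s,r]$ and $[r,t]$, with solutions $U_1$ and $U_2$. Thus
\[
Y(t)Y(s)^{-1}=U_2(t)\,W\,U_1(s)^{-1},\qquad W=E(t)E(r)^{-1}\,V\,E(r)E(s)^{-1},
\]
where $V=U_2(r)^{-1}U_1(r)$. We may assume that $U_1$, $U_2$ and $V$ are within $1/2$ of the identity in operator norm. Let $\sigma_1\ge\dots\ge\sigma_q$ be the singular values of $W$. Their logarithms differ by $O(1)$ from those for $Y(t)Y(s)^{-1}$, so
\begin{equation}\label{eq:sing}
d(H(s),H(t))=2\Big(\frac1q\sum_j\log^2\sigma_j\Big)^{1/2}+O(1).
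\end{equation}

Let $\theta_1\ge\dots\ge\theta_q$ be the numbers $\re(\zeta^j(\xi(t)-\xi(s)))$ in decreasing order. Every principal minor of $V$ has modulus at least $2^{-q}$, and the other factors of $W$ are diagonal. Since $\sigma_1\cdots\sigma_k$ bounds the modulus of every $k\times k$ minor of $W$,
\[
\sum_{j\le k}(\log\sigma_j-\lambda\theta_j)\ge-O(1)\qquad(1\le k\le q).
\]
For $k=q$ the sum equals $\log|\det V|=O(1)$. Summation by parts gives $\sum_j\theta_j(\log\sigma_j-\lambda\theta_j)\ge-C|\theta|$, where $|\theta|^2=\sum_j\theta_j^2=\frac q2|\xi(t)-\xi(s)|^2$. By the Cauchy--Schwarz inequality, $(\sum_j\log^2\sigma_j)^{1/2}\ge\lambda|\theta|-C$. With \eqref{eq:sing}, this proves \eqref{eq:short}.

\smallskip\noindent\emph{Step 4: long distances.}
By \eqref{eq:path}, $\re(\overline{w(r_0)}w(r))\ge1-\eps^2(r-r_0)^2/2$. Integrating with $r_0=(s+t)/2$ gives
\begin{equation}\label{eq:chord}
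|\xi(t)-\xi(s)|\ge(t-s)-\eps^2(t-s)^3/24.
\end{equation}
Fix an integer $N$ such that $h=\ell'/N\le\min(1,h_0/2)$. Put $H_l=H(lh)$, and let $m_l$ be the midpoint of $H_{l-1}$ and $H_{l+1}$. By \eqref{eq:CN}, \eqref{eq:short} and \eqref{eq:chord},
\[
d_\lambda(H_l,m_l)^2\le h^2-(h-\eps^2h^3/6)^2+O(1/\lambda)\le\eps^2h^4
\]
for large $\lambda$. Let $\beta_l=d_\lambda(H_0,H_l)$. Convexity of the distance gives $\beta_{l+1}-2\beta_l+\beta_{l-1}\ge-2\eps h^2$. Also $\beta_1\ge h-\eps h^2$ for large $\lambda$. Hence $\beta_{l+1}-\beta_l\ge h-(2l+1)\eps h^2$. Summing over $l$,
\[
\ell'-\eps\ell'^2\le d_\lambda(H(0),H(\ell'))\le\ell'+O(1/\lambda).
\]
For large $\lambda$ this holds for all pairs of points of $F$ at once. Since $|\ell'-\ell|\le\eps$ and $\eps$ is arbitrary, $\Sigma$ is matricial.
\end{proof}

Lemma~\ref{lem:products} and Propositions~\ref{prop:angles} and~\ref{prop:surfaces} prove Theorem~\ref{thm:A}(a).

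\section{From finite sets to curvature integrals}\label{sec:limit}

Let $UM$ be the unit tangent bundle of a Cartan--Hadamard manifold $M^n$. The \emph{supporting normals} of a nonempty compact set $X\subset M$ form the compact set
\[
\N(X)=\{(x,\nu)\in UM:\ x\in X,\ \langle\nu,\log_xy\rangle\le0\text{ for all }y\in X\}.
\]
Let $\Lambda$ be a closed $C^1$ manifold of dimension $n-1$ with a continuous Riemannian metric, and let $\Psi=(x,\nu)\colon\Lambda\to UM$ be Lipschitz. The covariant derivative $\nabla\nu\colon T\Lambda\to\nu^\perp$ exists almost everywhere. Put $J_\Psi=|\det\nabla\nu|$ and $-\Psi=(x,-\nu)$.

\begin{proposition}\label{prop:limit}
If $M$ is matricial and $\N(X)\subset\Psi(\Lambda)$, then
\[
\int_{\Psi^{-1}(\N(X))}J_\Psi\ge|\Sph^{n-1}|.
\]
\end{proposition}

\begin{proof}
Let $A=\Psi^{-1}(\N(X))$, and let $\omega=|\Sph^{n-1}|/n$ be the volume of the Euclidean unit ball. Fix $\eta\in(0,1)$. The constants below are independent of $\eta$. Cover $X$ by finitely many open balls $B_k$, centered in $X$ and of radius at most $\eta$, such that each $x^{-1}(\partial B_k)$ has measure zero. The compact sets $X_k=(X\cap\overline{B_k})\setminus\bigcup_{l<k}B_l$ cover $X$, and the compact sets $A_k=A\cap x^{-1}(X_k)$ overlap only in null sets.

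Use normal coordinates on $\overline{B_k}$. The metric satisfies $1\le(g_{ab})\le1+O(\eta^2)$, and the Christoffel symbols are $O(\eta)$. By the geodesic equation, $\log_pp'=p'-p+O(\eta|p-p'|^2)$. For $\xi\in T_pM$ write $\xi^\flat=(\sum_bg_{ab}(p)\xi^b)_a\in\R^n$. If $\xi\in T_pM$ and $\xi'\in T_{p'}M$ have length at most $1$ and satisfy $\langle\xi,\log_pp'\rangle\le0$ and $\langle\xi',\log_{p'}p\rangle\le0$, it follows that
\begin{equation}\label{eq:monotone}
(\xi^\flat-\xi'^\flat)\cdot(p-p')\ge-C_0\eta|p-p'|^2
\end{equation}
for a constant $C_0>0$. As in Minty's parametrization of monotone sets, define
\[
\Theta(p,\xi)=\xi^\flat+2C_0\eta\,p\in\R^n.
\]

Let $F_1\subset F_2\subset\cdots$ be finite subsets of $X$ with dense union. Write $\alpha_m(p)$ for the exterior angle of $F_m$ at $p$, and consider the sets
\begin{align*}
E_{k,m}&=\{\Theta(p,r\nu):\ (p,\nu)\in\N(F_m),\ p\in X_k,\ 0\le r\le1\},\\
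E_k&=\{\Theta(p,r\nu):\ (p,\nu)\in\N(X),\ p\in X_k,\ 0\le r\le1\}.
\end{align*}
By \eqref{eq:monotone}, distinct points $p$ contribute disjoint subsets of $E_{k,m}$. The subset contributed by $p$ has volume $\sqrt{\det g(p)}\,\omega\alpha_m(p)\ge\omega\alpha_m(p)$. So Proposition~\ref{prop:angles} gives $\sum_k|E_{k,m}|\ge\omega$.

Every limit of elements of $\N(F_m)$, as $m\to\infty$, belongs to $\N(X)$. So $E_{k,m}$ eventually lies in any given neighborhood of the compact set $E_k$, and $\limsup_m|E_{k,m}|\le|E_k|$. Thus $\sum_k|E_k|\ge\omega$.

The set $E_k$ is the image of $A_k\times[0,1]$ under the Lipschitz map $(a,r)\mapsto\Theta(x(a),r\nu(a))$. Its derivative in $r$ is $\nu+O(\eta)$, and its derivative in $a$ is $r\nabla\nu+O(\eta)$. So its Jacobian is at most $r^{n-1}J_\Psi+C\eta$. By the area formula,
\[
\omega\le\sum_k|E_k|\le\frac1n\int_AJ_\Psi+C\eta|\Lambda|.
\]
Let $\eta\to0$.
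\end{proof}

\begin{corollary}\label{cor:signs}
Let $M$ be matricial, and suppose that $X=x(\Lambda)$ has more than one point.
\begin{enumerate}
\item[(i)] If $\N(X)\subset\Psi(\Lambda)\cup(-\Psi)(\Lambda)$, then $\int_\Lambda J_\Psi\ge|\Sph^{n-1}|$.
\item[(ii)] If $\N(X)\subset\Psi(\Lambda)\cap(-\Psi)(\Lambda)$, then $\int_\Lambda J_\Psi\ge2|\Sph^{n-1}|$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $A_\pm=(\pm\Psi)^{-1}(\N(X))$. In case (i), apply Proposition~\ref{prop:limit} to $\Psi\sqcup(-\Psi)$ on $\Lambda\sqcup\Lambda$. In case (ii), apply it to $\Psi$ and $-\Psi$ separately. This gives the stated bounds for $\int_{A_+}J_\Psi+\int_{A_-}J_\Psi$. It remains to show that $J_\Psi=0$ almost everywhere on $A=A_+\cap A_-$.

Otherwise there is a density point $a_0\in A$ at which $\Psi$ is differentiable and $\nabla\nu$ maps onto $\nu^\perp$. Put $x_0=x(a_0)$. By the definition of $A$,
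\begin{equation}\label{eq:flat}
\langle\nu(a),\log_{x(a)}x(b)\rangle=0\qquad(a\in A,\ b\in\Lambda).
\end{equation}
Let $v$ lie in the image of $dx$ at $a_0$, and set $V(p)=d(\log_p)_{x_0}v$. In normal coordinates at $x_0$ we have $V(p)=v+O(|p|^2)$, so $\nabla V(x_0)=0$. Differentiating \eqref{eq:flat} in $b$ at $a_0$ gives $\langle\nu(a),V(x(a))\rangle=0$ for $a\in A$. This function and its derivative therefore vanish at the density point $a_0$. So $v$ is orthogonal to both $\nu(a_0)$ and $\nu(a_0)^\perp$, which shows that $dx=0$ at $a_0$.

Now \eqref{eq:flat} and its derivative in $a$ at $a_0$ show in the same way that $\log_{x_0}x(b)=0$ for every $b$. So $X$ is a point, a contradiction.
\end{proof}

Let $\Gamma=\partial\Omega$ be a convex hypersurface in any Cartan--Hadamard manifold. The outward unit normal of $\Gamma_1$ is a Lipschitz map $\Psi_1\colon\Gamma_1\to UM$. For $0\le t\le1$, let $\Psi_t$ be its composition with the geodesic flow for time $t-1$. If $t>0$, then $\Psi_t$ is the outward normal of $\Gamma_t$ composed with a bi-Lipschitz map $\Gamma_1\to\Gamma_t$, so $\G(\Gamma_t)=\int J_{\Psi_t}$. Since the geodesic flow is smooth, we may let $t\to0$ by dominated convergence. Also, $(x,\nu)\in\N(\Omega)$ exactly when $x$ is the point of $\Omega$ nearest to $\exp_x\nu$. Thus
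\begin{equation}\label{eq:normalcycle}
\G(\Gamma)=\int_{\Gamma_1}J_{\Psi_0},\qquad\Psi_0(\Gamma_1)=\N(\Omega).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}(b) and (c)]
The manifold $M$ is matricial. Part (b) follows from \eqref{eq:normalcycle} and Proposition~\ref{prop:limit} with $X=\Omega$. For (c), let $\Psi\colon\Lambda\to UM$ be the natural map, so that $J_\Psi=|\det A_\nu|$. Every supporting normal of the image of the submanifold is normal to the submanifold, and so is its negative. Hence Corollary~\ref{cor:signs}(ii) applies.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:rolling}

The case $n=2$ is contained in Theorem~\ref{thm:A}, so let $n\ge3$. Radial projection from an interior point of $\Omega$ is a bi-Lipschitz map from $\Gamma$ onto a sphere. So any $x,x'\in\Gamma$ are joined in $\Gamma$ by a path of length at most $Cd(x,x')$, and any two Lipschitz paths in $\Gamma$ with the same endpoints are Lipschitz homotopic in $\Gamma$.

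By hypothesis there are $x_0\in\Gamma$, a simply connected symmetric space $S$, and a linear isometry $I_0\colon T_{x_0}M\to T_{y_0}S$ with $I_0^*R^S=R$. In particular $S$ has nonpositive curvature. We transfer $\Gamma$ to $S$ by Cartan's development.

\smallskip\noindent\emph{Step 1: development.}
A Lipschitz path $c$ in $M$ starting at $x_0$ determines a path $y$ in $S$ and linear isometries $I(t)\colon T_{c(t)}M\to T_{y(t)}S$ by
\begin{equation}\label{eq:roll}
\dot y=I\dot c,\qquad\nabla_tI=0,\qquad(y,I)(0)=(y_0,I_0).
\end{equation}
If $c$ lies in $\Gamma$, then $I^*R^S=R$ along $c$, because both tensors are parallel. We claim that in this case the final value of $(y,I)$ depends only on the endpoint of $c$.

First let $c(s,t)$ be a smooth homotopy in $M$ with fixed endpoints, and solve \eqref{eq:roll} for each $s$. The quantities $e=\partial_sy-I\partial_sc$ and $E=\nabla_sI$ vanish at $t=0$ and satisfy
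\[
\nabla_te=E\,\partial_tc,\qquad
\nabla_tE=R^S(I\partial_tc,\,e+I\partial_sc)\,I-I\,R(\partial_tc,\partial_sc).
\]
By Gronwall's inequality,
\begin{equation}\label{eq:gronwall}
|e|+|E|\le C\sup|I^*R^S-R|,
\end{equation}
where $C$ depends only on $S$ and the Lipschitz constant of $c$.

Now let $c$ be a Lipschitz homotopy in $\Gamma$ with fixed endpoints. By mollification, it is a uniform limit of smooth homotopies $c_k$ in $M$ with the same endpoints and bounded Lipschitz constants. By \eqref{eq:roll} and \eqref{eq:gronwall}, the corresponding maps $(y_k,I_k)$ are uniformly Lipschitz, so a subsequence converges uniformly. The limit solves \eqref{eq:roll} for $c$, since these equations are linear in the $t$-derivatives, which converge weakly for each $s$. Hence $\sup|I_k^*R^S-R|\to0$, and $e_k,E_k\to0$ by \eqref{eq:gronwall}. At the final time $\partial_sc_k=0$, so the final value of $(y,I)$ is independent of $s$. This proves the claim.

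We obtain a Lipschitz map $\delta\colon\Gamma\to S$ and a Lipschitz family of isometries $I_x\colon T_xM\to T_{\delta(x)}S$ which satisfy the differential equations in \eqref{eq:roll} along every Lipschitz path in $\Gamma$. Integrating them along a path from $x$ to $x'$ of length at most $Cd(x,x')$ gives
\begin{equation}\label{eq:taylor}
\log_{\delta(x)}\delta(x')=I_x\log_xx'+O(d(x,x')^2).
\end{equation}
In particular $X=\delta(\Gamma)$ has more than one point. With $\Psi_0=(x,\nu)$ as in \eqref{eq:normalcycle}, put $\Psi=(\delta\circ x,I_x\nu)\colon\Gamma_1\to US$. Since $I$ is parallel, $\nabla(I_x\nu)=I_x\nabla\nu$ almost everywhere. Hence $\int J_\Psi=\G(\Gamma)$.

\smallskip\noindent\emph{Step 2: supporting normals.}
By Corollary~\ref{cor:signs}(i), applied in $S$, it remains to prove the following: if $x\in\Gamma$ and $(\delta(x),I_x\eta)\in\N(X)$, then $(x,\eta)$ or $(x,-\eta)$ belongs to $\N(\Omega)$. By \eqref{eq:taylor}, the assumption gives
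\begin{equation}\label{eq:prox}
\langle\eta,\log_xx'\rangle\le Cd(x,x')^2\qquad(x'\in\Gamma).
\end{equation}
Suppose that neither vector supports $\Omega$. Then $\langle\eta,v\rangle>0$ for some $v\in\log_x\Omega$. Let $\nu$ be a supporting normal of $\Omega$ at $x$. Since $\nu\ne-\eta$, the vector $v'=\eta+\nu$ has positive inner product with both $\eta$ and $\nu$. For $0<r<1$ we thus have $\exp_x(rv)\in\Omega$ and $\exp_x(rv')\notin\Omega$. So $\exp_x(rv_r)\in\Gamma$ for some $v_r$ on the segment $[v,v']$. But $\langle\eta,\cdot\rangle$ has a positive minimum on that segment, which contradicts \eqref{eq:prox} for small $r$. \qed

\section{Proof of Theorem \ref{thm:C}}\label{sec:monotone}

We use the interpolating function of \cite{GSt}. The new ingredient is an integral estimate, which replaces the pointwise estimates that required $n=3$ or $C^{1,1}$ regularity there.

\begin{lemma}\label{lem:MA}
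Let $u$ be a convex function on a Cartan--Hadamard manifold which is locally $C^{1,1}$ near a bounded Borel set $E$. Suppose that $|\nabla u|\le L$ on $E$, where $L>0$. Then
\[
\int_E\det(1+\nabla^2u/L)\le\operatorname{vol}\{y:d(y,E)\le1\}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(x)=\exp_x(\nabla u(x)/L)$ and $\rho_y=\frac12d(\cdot,y)^2$. If $y=\Phi(x)$, then $x$ is a critical point of the strictly convex function $\rho_y+u/L$. So $\Phi$ is injective on $E$. Differentiating $\log_x\Phi(x)=\nabla u(x)/L$ gives, as in \cite{CMS},
\[
d\Phi=d\exp_x\circ(\nabla^2\rho_y+\nabla^2u/L)
\]
almost everywhere. Since $K\le0$, $d\exp_x$ does not decrease lengths and $\nabla^2\rho_y\ge1$. So the Jacobian of $\Phi$ is at least $\det(1+\nabla^2u/L)$. The area formula completes the proof.
\end{proof}

We quote three facts from \cite[Lemmas~2.1, 2.2 and~2.4]{GSt}. The squared distance from a convex set is locally $C^{1,1}$. The functional $\G$ is continuous on convex hypersurfaces in the Hausdorff distance. Finally, let $\gamma'$ and $\Gamma'$ be convex hypersurfaces, with $\gamma'$ inside $\Gamma'$, which are level sets of a convex function $u$ that is $C^{1,1}$ with $\nabla u\ne0$ on the closed region $W$ between them. Then the comparison formula of \cite{GSp} gives
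\begin{equation}\label{eq:comparison}
\G(\Gamma')-\G(\gamma')\ge\int_W\mathcal F,\qquad
\mathcal F=\sum_{1\le i\ne j<n}\Big(\prod_{l\ne i,j,n}\kappa_l\Big)A_{jn}R_{ijin}.
\end{equation}
Here $A=\nabla^2u/|\nabla u|$, $e_n=\nabla u/|\nabla u|$, and $e_1,\dots,e_{n-1}$ are principal directions of the level sets, with principal curvatures $\kappa_l$.

Let $\Omega$ and $D$ be the convex bodies bounded by $\Gamma$ and $\gamma$, with distance functions $d_\Omega$ and $d_D$. Take $\eps\in(0,1)$ so small that $\gamma_\eps$ lies in the interior of $\Omega$. Take $\lambda\in(0,\eps)$ with $\lambda\max_\Omega d_D<\eps^2$, and set
\[
u=\lambda d_D+d_\Omega^2,\qquad\gamma'=\gamma_\eps,\qquad\Gamma'=\{u=\eps^2\}.
\]
In the interior of $\Omega\setminus D$ the function $|\nabla u|=\lambda$ is constant, so $A_{jn}=0$ and $\mathcal F=0$. The rest of $W$ lies, up to a null set, in $V=\{0<d_\Omega\le\eps\}$. On $V$ we have $\langle\nabla d_D,\nabla d_\Omega\rangle\ge0$, since the convex function $d_\Omega$ is nondecreasing along rays starting in $D$. Hence
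\[
2d_\Omega\le|\nabla u|\le3\eps\quad\text{on }V.
\]
Since $R$ agrees on $\Gamma$ with a tensor of constant curvature, we also have $|R_{ijin}|\le Cd_\Omega$ on $V$ for $i\ne j$, $i,j<n$. Here and below, $C$ is independent of $\lambda$ and $\eps$.

For $l,l'<n$ we have $A_{ll'}=\kappa_l\delta_{ll'}$. So the coefficient of $R_{ijin}$ in \eqref{eq:comparison} is, up to sign, the minor of $A$ obtained by deleting rows $i,n$ and columns $i,j$. As $A\ge0$, each $k\times k$ minor of $A$ is bounded in modulus by the product of the $k$ largest eigenvalues, and hence by $\det(1+A)$. Therefore
\[
|\mathcal F|\le C|\nabla u|\det(1+A)\quad\text{almost everywhere on }V.
\]
Let $L_k=3\eps2^{-k}$ and $V_k=V\cap\{L_k/2<|\nabla u|\le L_k\}$ for $k\ge0$. By Lemma~\ref{lem:MA},
\[
\int_V|\mathcal F|\le C\sum_kL_k\int_{V_k}\det(1+\nabla^2u/L_k)\le C\operatorname{vol}\{d_\Omega\le2\}\sum_kL_k\le C\eps.
\]
Thus $\G(\Gamma')\ge\G(\gamma_\eps)-C\eps$. As $\lambda\to0$ we have $\Gamma'\to\Gamma_\eps$, so $\G(\Gamma_\eps)\ge\G(\gamma_\eps)-C\eps$. Letting $\eps\to0$ completes the proof. \qed

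\begin{remark}\label{rem:nonmonotone}
Theorem~\ref{thm:C} fails under the weaker hypothesis of Theorem~\ref{thm:B}. In $\Hy^2\times\R$, let $r$ be the distance from a point of $\Hy^2$ and $t$ the coordinate on $\R$. A plane with unit normal $\nu$ has curvature $-\langle\nu,\partial_t\rangle^2$. By the Gauss--Bonnet theorem, a smooth convex surface has $\G=4\pi+\int\langle\nu,\partial_t\rangle^2>4\pi$. For the convex surface $\Gamma^L=\{r^2+t^2/L^2=1\}$, projection to $\Hy^2$ gives
\[
\G(\Gamma^L)=4\pi+2\int_{\{r<1\}}|\langle\nu,\partial_t\rangle|\longrightarrow4\pi\qquad(L\to\infty).
\]
So for large $L$, the surface $\Gamma^L$ has smaller total curvature than the sphere $\{r^2+t^2=1/4\}$ inside it.
\end{remark}

\end{document}
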